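\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cS{\mathcal S}
\newcommand\eps{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\vac{\delta_\emptyset}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sn}[1]{\lVert #1\rVert_{\mathrm S}}
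\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title{Multiscale analysis and localization at finite energy for disordered quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove localization at finite energy for quantum spin systems on $\Z^d$, in every dimension, in which spins in random fields bounded away from zero are coupled by an arbitrary weak short-range interaction. No conservation law is assumed. Given any energy $E$, if the interaction is weak enough, the Hamiltonian of the infinite system in its ground state representation has pure point spectrum of finite multiplicity below $E$. Its eigenvectors are created from the ground state by quasi-local operators, and dynamical localization holds in expectation. The proof carries the multi-particle multiscale analysis over to a Fock space of dressed excitations whose number is not conserved.
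\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020).} Primary 82B44; Secondary 47B80, 81Q10, 82B10.

\medskip\noindent\textbf{Keywords.} Many-body localization, disordered quantum spin systems, multiscale analysis, dynamical localization, Wegner estimates, dressing transformation.

\tableofcontents

\section*{Introduction}

A disordered quantum spin system consists of infinitely many spins, each in its own random field, coupled by a short-range interaction. Without the interaction, an excitation of the ground state stays where it was created. Whether this remains true with the interaction is a basic question about many-body localization, going back to Fleishman and Anderson \cite{FA} and to Basko, Aleiner and Altshuler \cite{BAA}.

For a fixed number of interacting particles, localization was established by Chulaevsky and Suhov \cite{CS} and by Aizenman and Warzel \cite{AW}. Klein and Nguyen \cite{KN1,KN2} developed a bootstrap multiscale analysis for such systems, on the lattice and in the continuum, and Fauser and Warzel \cite{FW} treated interactions of infinite range.

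For infinitely many degrees of freedom, localization is known in models with special structure. The XY chain reduces to free fermions \cite{HSS}. In the Holstein model \cite{MS}, a single particle is coupled to oscillators that do not interact with one another. The results closest to ours concern the random XXZ chain in the Ising phase. There, localization was proved in the droplet spectrum by Beaud and Warzel \cite{BW} and by Elgart, Klein and Stolz \cite{EKS}, and then in any fixed energy interval by Elgart and Klein \cite{EK1,EK2}. These proofs use that the chain conserves the number of flipped spins and has a product ground state. For a chain with neither property, Imbrie \cite{I} derived localization from an unproved assumption on level statistics. De Roeck, Giacomin, Harakeh and Huveneers \cite{DGHH} obtained it unconditionally on rare stretches of the chain.

In this article we prove localization in any fixed energy interval, in every dimension, for an arbitrary weak short-range interaction, provided the random fields are bounded away from zero. The ground state is then typically entangled, and an excitation can split into several others. The result covers the Ising model in longitudinal and transverse fields and the XYZ model. To our knowledge, pure point spectrum above the ground state was not known for a general interaction in any dimension. As in \cite{EK1}, the admissible strength of the interaction depends on the energy interval. We prove nothing about states of positive energy density.

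Section~\ref{secmain} contains the definitions and results. Theorem~\ref{thmloc} is the localization theorem. Proposition~\ref{propdress}, proved in the appendices, rewrites the system in terms of dressed excitations, and Theorem~\ref{thmmsa} is the multiscale analysis for these excitations. The Wegner estimates are in Section~\ref{secweg}, the remaining tools in Section~\ref{sectool}, and the initial step in Section~\ref{secinit}. Theorem~\ref{thmmsa} is proved in Section~\ref{secmsa}, and localization is derived from it in Section~\ref{secloc}.

Our starting point is the scheme of Klein and Nguyen \cite{KN2}, which builds on \cite{CS,AW}. In that scheme, configurations are compared in the Hausdorff distance, partially interactive boxes are controlled by an induction hypothesis, and resonances between partially separated boxes are excluded by a Wegner estimate that averages over a single face. We observe that none of these steps needs a conserved particle number. It suffices that each local term of the Hamiltonian annihilate the vacuum on its support. Such a term may change the number of excitations, but it moves a configuration only a short way in the Hausdorff distance, and it cannot empty an isolated region. The induction on the number of particles is then replaced by an induction on the energy, as in \cite{EK1}.

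A general interaction does not annihilate the vacuum. We arrange this by a unitary dressing transformation. Such transformations are well known in the perturbation theory of gapped ground states \cite{Al,BHM,DS}, and ours is closest to that of De Roeck and Sch\"utz \cite{DS}. We give a full construction because we need each dressed term to depend analytically on the fields in its support, and on no others. The dressed Hamiltonian is neither linear nor monotone in the individual fields, and the number of excitations in a box is unbounded. We deal with the first difficulty by shifting all the fields in a face together, and with the second by a weighted $\ell^1$ estimate.

\section{Main definitions and results}\label{secmain}

Distances in $\Z^d$ are taken in the maximum norm, and $B_r(X)=\{z\in\Z^d:\dist(z,X)\le r\}$. Connectedness refers to nearest neighbor bonds, so $\diam Z<|Z|$ for a finite connected set $Z$.

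A \emph{configuration} is a finite subset of $\Z^d$, the set of flipped spins. For $\La\subset\Z^d$, let $\cF(\La)$ be the Hilbert space with orthonormal basis $\delta_X$, indexed by the configurations $X\subset\La$, and let $\cF^+(\La)$ be the orthogonal complement of $\vac$. We write $O(X,Y)=\scal{\delta_X,O\delta_Y}$. The raising operator at $x$ is $\sigma_x^+$, and
\[
n_x=\sigma_x^+(\sigma_x^+)^*,\qquad N=\sum_xn_x,\qquad \sigma_X^+=\prod_{x\in X}\sigma_x^+ .
\]
The algebra of the spins in a finite set $Z$ is $\cA_Z$, and $\cA$ is the norm closure of $\bigcup_Z\cA_Z$. It acts on $\cF(\Z^d)$.

\begin{definition}\label{defmodel}
The disordered spin Hamiltonian in a finite set $\La\subset\Z^d$ is
\begin{equation}
H_\La=\sum_{x\in\La}\omega_xn_x+\eps\sum_{Z\subset\La}V_Z,\qquad\eps>0,
\end{equation}
where:
\begin{enumerate}
\item The $\omega_x$ are independent random variables with values in an interval $[1,M]$. Their densities $\rho_x$, as functions on $\mathbb R$, have total variation at most $b<\infty$.
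\item The $V_Z\in\cA_Z$ are nonrandom self-adjoint operators, indexed by the finite connected sets $Z$, with $\sup_x\sum_{Z\ni x}e^{6|Z|}\norm{V_Z}\le1$.
\end{enumerate}
\end{definition}

After rescaling $\eps$, condition (ii) holds for every uniformly bounded interaction of finite range. Condition (i) allows uniform distributions.

For small $\eps$ we shall see that $H_\La$ has a unique ground state, and that these states converge to a state $\varphi$ on $\cA$ as $\La\uparrow\Z^d$. Let $(\cH,\pi,\Omega)$ be the GNS representation of $\varphi$, and let $\tau_t$ be the infinite volume dynamics \cite[Theorem~6.2.4]{BR}. The Hamiltonian $H$ of the infinite system is defined on $\cH$ by $e^{itH}\pi(A)\Omega=\pi(\tau_t(A))\Omega$. It measures energy from the ground state.

\begin{theorem}\label{thmloc}
Given $E\ge1$ and $\zeta\in(0,1)$, there is $\eps_0=\eps_0(d,b,E,\zeta)>0$ such that the following statements are true for $\eps\le\eps_0$.
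\begin{enumerate}
\item \emph{(Spectral localization)} Almost surely, the spectrum of $H$ in $[0,E)$ is pure point, and each eigenvalue in $[0,E)$ has finite multiplicity.
\item \emph{(Eigenstate localization)} Almost surely, every eigenvector of $H$ with eigenvalue in $[0,E)$ equals $\pi(O)\Omega$ for some $O\in\cA$ such that
\begin{equation}
\dist\bigl(O,\cA_{B_r(0)}\bigr)\le C_Oe^{-r^\zeta}\quad\text{for all } r\ge1 .
\end{equation}
\item \emph{(Dynamical localization)} Let $Z,Z'$ be cubes of side at most $\ell$ at distance $s$, and let $A\in\cA_Z$ and $A'\in\cA_{Z'}$ have norm at most one. Set $\Psi_f=f(H)\pi(A)\Omega$. Then
\begin{align}
\E\sup_f\bigl|\scal{\Psi_f,\pi(A')\Psi_f}-\varphi(A')\norm{\Psi_f}^2\bigr|&\le C_\ell e^{-s^\zeta},\label{dyn1}\\
\E\sup_f\bigl|\scal{\Omega,\pi(A')\Psi_f}-\varphi(A')\scal{\Omega,\Psi_f}\bigr|&\le C_\ell e^{-s^\zeta},\label{dyn2}
\end{align}
where $f$ ranges over the Borel functions with $|f|\le\chi_{[0,E)}$. In particular, these bounds hold uniformly in time for $f(\lambda)=e^{-it\lambda}\chi_{[0,E)}(\lambda)$.
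\end{enumerate}
\end{theorem}

\begin{remarks}
(i) The constants do not depend on $V$. Hence the couplings and the signs of the fields may also be random, independently of $\omega$: condition on them, and reverse the spins whose field is negative. An example, in terms of Pauli matrices, is
\[
\sum_xh_x\sigma_x^{(3)}+\eps\sum_x\gamma_x\sigma_x^{(1)}+\eps\sum_{\scal{x,y}}J_{xy}\sigma_x^{(3)}\sigma_y^{(3)},
\]
with bounded couplings and $|h_x|=\omega_x/2$.

\noindent(ii) If $M>2$, one excitation can have the same energy as two. No separation between the sectors with different numbers of excitations is assumed.
\end{remarks}

We now describe the dressed system. Let $O$ be a bounded analytic $\cA_Z$-valued function of $(\omega_x)_{x\in Z}\in\{\operatorname{Re}z>\frac12\}^Z$. Set $\bar O(X,Y)=\sup_\omega|O(X,Y)|$, and let $\sn O$ be the largest row or column sum of the matrix $\bar O$. This norm is submultiplicative, dominates the operator norm, and does not change when $Z$ is enlarged. An \emph{interaction} is a family $\Phi=(\Phi_Z)$ of such functions, indexed by the finite connected sets. We put
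\begin{equation}
\norm\Phi_\kappa=\sup_x\sum_{Z\ni x}e^{\kappa|Z|}\sn{\Phi_Z},\qquad \Phi_\La=\sum_{Z\subset\La}\Phi_Z .
\end{equation}
We call $\Phi$ \emph{regular} if $\Phi_Z(X,\emptyset)=\Phi_Z(\emptyset,X)=0$ for all $X\subset Z$.

\begin{proposition}[Dressing]\label{propdress}
There are absolute constants $\eps_1,C_1>0$ such that for $\eps\le\eps_1$ there exist a regular interaction $W$, self-adjoint for real $\omega$, and unitaries $U_\La\in\cA_\La$, with the following properties.
\begin{enumerate}
\item $\eta:=\norm W_2\le C_1\eps\le\frac14$.
\item For finite $\La$ there is a real number $c_\La=c_\La(\omega)$ such that
\begin{equation}
U_\La H_\La U_\La^*=c_\La+K_\La,\qquad K_\La=\sum_{x\in\La}\omega_xn_x+W_\La .
\end{equation}
\item The maps $\alpha_\La(A)=U_\La AU_\La^*$ converge pointwise to an automorphism $\alpha$ of $\cA$. If $Z\subset\La$ is a cube and $A\in\cA_Z$, then
\begin{equation}\label{qloc}
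\norm{\alpha^{\pm1}(A)-\alpha_\La^{\pm1}(A)}\le C_{|Z|}\norm Ae^{-\dist(Z,\La^c)} .
\end{equation}
Moreover $|\alpha(A)(X,\emptyset)|\le m_A(X)$ for a nonrandom function $m_A$ with
\begin{equation}\label{major}
\sum_{X\ne\emptyset}m_A(X)\,e^{\max_{x\in X}\dist(x,Z)}\le C_{|Z|}\norm A .
\end{equation}
\item $K=K_{\Z^d}$ is essentially self-adjoint on the finitely supported vectors, and $f(K_\La)(X,Y)\to f(K)(X,Y)$ as $\La\uparrow\Z^d$ for bounded continuous $f$. The state $\varphi$ exists, and $(\cH,\pi,\Omega,H)$ is unitarily equivalent to $(\cF(\Z^d),\alpha,\vac,K)$.
\end{enumerate}
\end{proposition}

\textbf{From now on we assume $\eps\le\eps_1$, fix $E\ge1$, and set $k=\lceil4E\rceil+4$.} A configuration $X$ is \emph{low} if $1\le|X|\le k$, and \emph{high} if $|X|>k$. A finite set $\La$ contains at most $|\La|^k$ low configurations. We write $\omega(X)=\sum_{x\in X}\omega_x$. The letter $C$ denotes constants depending only on $d$, $b$, $E$ and the exponents in play.

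The Hausdorff distance between nonempty configurations is
\[
d_H(X,Y)=\max\Bigl\{\max_{x\in X}\dist(x,Y),\ \max_{y\in Y}\dist(y,X)\Bigr\}.
\]
Since $W$ is regular, $W_Z(X,Y)\ne0$ forces $X\setminus Z=Y\setminus Z$ and that both $X$ and $Y$ meet $Z$. In that case $d_H(X,Y)\le\diam Z$. So the nonrandom symmetric matrix $w=\sum_Z\bar W_Z$ satisfies
\begin{equation}\label{row}
\sum_Yw(X,Y)e^{d_H(X,Y)}\le\eta|X| .
\end{equation}
By the Schur test, $\pm W_\La\le\eta N$, and hence $K_\La\ge\frac34N$. Thus $\vac$ is the unique ground state of $K_\La$. The restriction $K_\La^+$ to the invariant subspace $\cF^+(\La)$ is at least $\frac34$, and by the min-max principle
\begin{equation}\label{count}
\tr\chi_{(-\infty,E+2]}(K_\La^+)\le|\La|^k .
\end{equation}
Note that $K_\La$ depends only on the fields in $\La$. We set $R_\La(\lambda)=(K_\La^+-\lambda)^{-1}$, with matrix elements $R_\La(\lambda;X,Y)$, and $P_\lambda=\chi_{\{\lambda\}}(K_\La)$.

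For a random variable $\xi$ and $q\ge1$, let $[\xi]_q=(\E|\xi|^{1/q})^q$. The exponent used at scale $L\ge1$ is $q(L)=4+3\log L$.

\begin{theorem}[Multiscale analysis]\label{thmmsa}
Given $\zeta\in(0,1)$, there are $p_0>0$ and $L_1<\infty$, depending only on $d,b,E,\zeta$, with the following property. Suppose that
\begin{equation}\label{hyp}
[R_\La(\lambda;X,Y)]_4\le p_0|\La|^{k+1}
\end{equation}
for all $\lambda\le E$, all finite $\La$, and all distinct low $X,Y\subset\La$. Then, for low $X,Y\subset\La$:
\begin{enumerate}
\item If $\La$ is finite, $\lambda\le E$, and $d_H(X,Y)\ge L\ge1$, then
\begin{equation}
[R_\La(\lambda;X,Y)]_{q(L)}\le|\La|^{k+1}e^{-L^\zeta}.
\end{equation}
\item If $\La$ is finite or $\La=\Z^d$, and $L=d_H(X,Y)\ge L_1$, then with probability at least $1-e^{-L^\zeta}$ we have
\begin{equation}\label{conc}
\sum_{\lambda\le E}|P_\lambda(X,Y)|\le e^{-L^\zeta},\qquad
\sup_{\lambda\le E}\min\bigl\{\norm{P_\lambda\delta_X},\norm{P_\lambda\delta_Y}\bigr\}\le e^{-L^\zeta}.
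\end{equation}
\end{enumerate}
\end{theorem}

Theorem~\ref{thminit} verifies \eqref{hyp} for small $\eps$.

\begin{corollary}[Localization]\label{corloc}
Suppose that conclusion (ii) of Theorem~\ref{thmmsa} holds with an exponent $\zeta_*\in(0,1)$. Then the conclusions of Theorem~\ref{thmloc} hold for every $\zeta\in(0,\zeta_*)$.
\end{corollary}

Together, Theorems~\ref{thmmsa} and \ref{thminit} and Corollary~\ref{corloc} prove Theorem~\ref{thmloc}.

\section{Wegner estimates}\label{secweg}

\subsection{Boxes, faces and partial separation}

\begin{definition}
Let $X\subset\La$ be low and $r\ge1$. The box of radius $r$ at $X$ is $D=D_r(X)=\La\cap B_r(X)$. Its faces are the connected components of $D$ that meet $X$. Two boxes are partially separated if one of them has a face disjoint from the other.
\end{definition}

We have $|D|\le k(3r)^d$, and each face has diameter less than $3kr$. Consequently, $D_r(X)$ and $D_r(Y)$ are partially separated when $d_H(X,Y)\ge5kr$.

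The terms of $W$ have connected supports, so $K_D$ is the sum of the Hamiltonians of the components of $D$. By regularity, it leaves invariant the space
\[
\cH_X=\bigotimes_{F\text{ a face of }D}\cF^+(F)\subset\cF^+(D),
\]
in which the other components are empty. Let $\Sigma_X$ be the spectrum of $K_D$ on $\cH_X$. For $\lambda\notin\Sigma_X$, let $u_\lambda\in\cH_X$ be the solution of
\begin{equation}\label{defu}
(K_D-\lambda)u_\lambda=\delta_X .
\end{equation}
Then $u_\lambda=R_D(\lambda)\delta_X$ whenever the right side is defined, and
\begin{equation}\label{supp}
u_\lambda(Y)=0\quad\text{if } Y\not\subset D\ \text{ or }\ d_H(X,Y)\ge3kr .
\end{equation}

\subsection{The Wegner estimates}

\begin{theorem}\label{thmweg}
For every finite nonempty $\La$, $\lambda\le E+1$, and $t>0$,
\begin{equation}\label{weg}
\P\{\dist(\lambda,\sigma(K_\La^+))\le t\}\le(5b+1)|\La|^{k+1}t .
\end{equation}
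In particular, $[\,\norm{R_\La(\lambda)}\,]_2\le C|\La|^{k+1}$.
\end{theorem}

\begin{proof}
We may assume $t\le1$. As in Wegner's original argument \cite{We}, we shift all fields by the same amount $s\ge0$. Cauchy's estimate on a disc of radius $\frac12$ bounds the entries of $\frac d{ds}W_\La(\omega+s)$ by $2w$. By \eqref{row} and the Schur test,
\[
\tfrac d{ds}K_\La^+(\omega+s)\ge(1-2\eta)N\ge\tfrac12 .
\]
Let $\nu(\omega)$ be the number of eigenvalues of $K_\La^+(\omega)$ that are at most $\lambda+t$. The shift by $5t$ raises every eigenvalue by at least $5t/2$. So the number of eigenvalues in $[\lambda-t,\lambda+t]$ is at most $\nu(\omega)-\nu(\omega+5t)$. The joint densities of $\omega$ and $\omega+5t$ in $\La$ differ in $L^1$ by at most $5tb|\La|$, and $0\le\nu\le|\La|^k$ by \eqref{count}. This gives \eqref{weg}.

For the last claim, note that $\P\{\xi\ge y\}\le A/y$ for all $y>0$ implies $\E\sqrt\xi\le2\sqrt A$.
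\end{proof}

\begin{corollary}\label{corweg}
If $D_r(X)$ and $D_r(Y)$ are partially separated and $0<t\le1$, then
\[
\P\{\exists\lambda\le E:\ \dist(\lambda,\Sigma_X)\le t\text{ and }\dist(\lambda,\Sigma_Y)\le t\}\le Cr^{d(3k+1)}t .
\]
\end{corollary}

\begin{proof}
Say that the face $F$ of $D_r(X)$ is disjoint from $D_r(Y)$. Then $\Sigma_X=\sigma(K_F^+)+\Sigma'$, where $\Sigma'\subset[0,\infty)$ comes from the other faces, and $\Sigma'=\{0\}$ if there are none. Neither $\Sigma'$ nor $\Sigma_Y$ depends on the fields in $F$.

On the event in question, there are $\mu\in\Sigma'$ and $\mu'\in\Sigma_Y$, both at most $E+1$, with $\dist(\mu'-\mu,\sigma(K_F^+))\le2t$. By \eqref{count} there are at most $Cr^{2dk}$ such pairs. Condition on the fields outside $F$ and apply \eqref{weg} in $F$ to each pair.
\end{proof}

\section{Toolkit for the multiscale analysis}\label{sectool}

\subsection{Deterministic estimates}

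A box contains exponentially many configurations. The first lemma shows that only the low ones matter.

\begin{lemma}\label{lemhigh}
Let $\La$ be finite, and let $g\ge0$ and $\phi>0$ be functions of the nonempty configurations in $\La$. Assume that $\phi(Y)\le e^{d_H(Y,Y')}\phi(Y')$ for all $Y,Y'$, and that
\begin{equation}\label{sub}
\tfrac12|Y|g(Y)\le\sum_{Y'}w(Y,Y')g(Y')\quad\text{for all high } Y .
\end{equation}
Then $\sum_Y|Y|g(Y)\phi(Y)\le2k\sum_{Y\ \mathrm{low}}g(Y)\phi(Y)$.
\end{lemma}

\begin{proof}
By \eqref{sub} and \eqref{row}, the high configurations contribute at most $2\eta\le\frac12$ of the sum on the left.
\end{proof}

For $\lambda\le E$ and high $Y$ we have $\omega(Y)-\lambda\ge|Y|/2$. Therefore $g=|\psi|$ satisfies \eqref{sub} whenever $(K_\La-\lambda)\psi$ vanishes on the high configurations. Since $w$ does not depend on $\lambda$ or $\omega$, the inequality \eqref{sub} is preserved by sums, suprema and expectations.

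The same argument gives a Combes--Thomas bound.

\begin{lemma}\label{lemct}
If $\La$ is finite and $\lambda\le0$, then $|R_\La(\lambda;Y,X)|\le2e^{-d_H(X,Y)}$.
\end{lemma}

\begin{proof}
The function $g(Y)=|R_\La(\lambda;Y,X)|$ satisfies $|Y|g(Y)\le\delta_X(Y)+\sum_{Y'}w(Y,Y')g(Y')$. By \eqref{row}, the sum $S=\sum_Y|Y|g(Y)e^{d_H(X,Y)}$ obeys $S\le1+\eta S$.
\end{proof}

Given a box $D_r(X)$ and a function $g$ of the nonempty configurations in it, set
\begin{equation}
T(g)=\sum_Y|Y|\,|g(Y)|\,e^{-(r-d_H(X,Y))_+} .
\end{equation}
With $u_\lambda$ as in \eqref{defu}, let $v_\lambda=(K_\La-\lambda)u_\lambda-\delta_X$.

\begin{lemma}\label{lemres}
Let $\La$ be finite or $\Z^d$, and let $D=D_r(X)$.
\begin{enumerate}
\item Let $I\subset(-\infty,E]$ be at positive distance from $\Sigma_X$. Put $\bar u=\sup_{\lambda\in I}|u_\lambda|$ and $\bar v=\sup_{\lambda\in I}|v_\lambda|$. Then
\begin{equation}\label{Tlow}
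\norm{\bar v}_{\ell^1}\le T(\bar u)\le2k\sum_{Y\ \mathrm{low}}\bar u(Y)e^{-(r-d_H(X,Y))_+}.
\end{equation}
\item Let $\La$ be finite, $X'\subset\La$ low, and $\lambda\le E$ outside $\sigma(K_\La^+)\cup\Sigma_X$. If $d_H(X,X')\ge3kr$, then
\begin{equation}\label{one}
|R_\La(\lambda;X',X)|\le T(u_\lambda)\norm{R_\La(\lambda)} .
\end{equation}
If $\dist(X,X')>2r$ and $\lambda\notin\Sigma_{X'}$, then, with primes referring to $D_r(X')$,
\begin{equation}\label{two}
|R_\La(\lambda;X',X)|\le T(u_\lambda)\,T'(u'_\lambda)\bigl(1+\norm{R_\La(\lambda)}\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $v_\lambda=\sum W_Zu_\lambda$, summed over the $Z\subset\La$ not contained in $B_r(X)$. Such a term acts on $\delta_Y$ only if $Z$ contains some $y\in Y$, and then $\diam Z\ge r-\dist(y,X)\ge r-d_H(X,Y)$. Summing over $y$ and $Z$ gives $\norm{\bar v}_{\ell^1}\le\eta T(\bar u)$. The second inequality is Lemma~\ref{lemhigh}.

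(ii) We drop $\lambda$ from the notation. By definition of $v$, we have $R_\La\delta_X=u-R_\La v$. In both cases $u(X')=0$ by \eqref{supp}, so
\[
R_\La(X',X)=-\scal{R_\La\delta_{X'},v}.
\]
With (i), this proves \eqref{one}. In the second case, substitute $R_\La\delta_{X'}=u'-R_\La v'$. The term $\scal{R_\La v',v}$ is bounded by $T(u)T'(u')\norm{R_\La}$.

It remains to bound $\scal{u',v}$. Nonempty configurations $Y\subset D_r(X)$ and $Y'\subset D_r(X')$ are disjoint, so $W_Z(Y',Y)\ne0$ requires $Y\cup Y'\subset Z$. Each $y\in Y$ has $\dist(y,X)\le\min\{r,d_H(X,Y)\}$, and likewise for $Y'$. Hence
\[
\diam Z\ge(r-d_H(X,Y))_++(r-d_H(X',Y'))_+ .
\]
Summing over $Z$, $Y$ and $Y'$ gives $|\scal{u',v}|\le\eta T(u)T'(u')$.
\end{proof}

\subsection{Fractional moments}

The quantity $[\xi]_q$ is nonincreasing in $q$ and multiplicative for independent random variables. H\"older's inequality and the subadditivity of $y\mapsto y^{1/q}$ give
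\begin{equation}\label{mom}
[\xi\xi']_{q+2}\le[\xi]_q[\xi']_2,\qquad\Bigl[\sum_{i=1}^n\xi_i\Bigr]_q\le n^q\max_i[\xi_i]_q .
\end{equation}
For $j=0,1,2,\dots$ and $L\ge1$, let $E_j=\min\{E,3j/4\}$ and
\begin{equation}
a_j(L)=\sup|\La|^{-(k+1)}[R_\La(\lambda;X,Y)]_{q(L)} .
\end{equation}
The supremum is over $\lambda\le E_j$, finite $\La$, and low $X,Y\subset\La$ with $d_H(X,Y)\ge L$. It is finite by Theorem~\ref{thmweg}, which also shows that for fixed $\lambda$ all these resolvents exist almost surely. Lemma~\ref{lemct} gives $a_0(L)\le2e^{-L}$.

\subsection{Partially and fully interactive boxes}

\begin{definition}
The box $D_r(X)$ is partially interactive if $\diam X>3kr$, and fully interactive otherwise.
\end{definition}

\begin{lemma}\label{lemT}
Let $j\ge1$, $\lambda\le E_j$, $r\ge2$, and $1\le s\le r$. For every box $D_r(X)$,
\begin{equation}\label{TFI}
[T(u_\lambda)]_{q(r)}\le e^{C\log^2r}\bigl(a_j(s)+e^{s-r}\bigr).
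\end{equation}
If the box is partially interactive, then
\begin{equation}\label{TPI}
[T(u_\lambda)]_{q(r)}\le e^{C\log^2r}\bigl(a_{j-1}(s)+e^{-s}+e^{s-r}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write $D=D_r(X)$ and $q=q(r)$. The last sum in \eqref{Tlow}, for $I=\{\lambda\}$, has at most $|D|^k$ terms. A term with $d_H(X,Y)<s$ is at most $e^{s-r}\norm{R_D(\lambda)}$. By \eqref{mom} and Theorem~\ref{thmweg},
\begin{equation}\label{Tred}
[T(u_\lambda)]_q\le e^{C\log^2r}\Bigl(\max_Y[u_\lambda(Y)]_q+e^{s-r}\Bigr),
\end{equation}
where $Y$ ranges over the low configurations with $d_H(X,Y)\ge s$. Since $q\ge q(s)$, we have $[u_\lambda(Y)]_q\le|D|^{k+1}a_j(s)$. This proves \eqref{TFI}.

Suppose now that $\diam X>3kr$. Then $X$ is the union of nonempty sets $X_1,X_2$ with $\dist(X_1,X_2)>3r$. The sets $D_i=D_r(X_i)$ are disjoint and not adjacent, so $K_D=K_{D_1}\otimes1+1\otimes K_{D_2}$, and the two summands are independent.

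If $u_\lambda(Y)\ne0$, both sets $Y_i=Y\cap D_i$ are nonempty. If also $d_H(X,Y)\ge s$, then $d_H(X_i,Y_i)\ge s$ for some $i$, say $i=1$. Expanding in the spectral projections $P^{(2)}_\mu$ of $K_{D_2}^+$,
\[
u_\lambda(Y)=\sum_\mu P^{(2)}_\mu(Y_2,X_2)\,R_{D_1}(\lambda-\mu;Y_1,X_1),\qquad\sum_\mu|P^{(2)}_\mu(Y_2,X_2)|\le1 .
\]
By Lemma~\ref{lemct}, the eigenvalues $\mu>E$ contribute at most $2e^{-s}$ in total. There are at most $|D|^k$ other eigenvalues. Each is at least $\frac34$, so $\lambda-\mu\le E_{j-1}$. Conditioning on the fields in $D_2$, we obtain
\[
\E|u_\lambda(Y)|^{1/q}\le|D|^k\bigl(|D|^{k+1}a_{j-1}(s)\bigr)^{1/q}+(2e^{-s})^{1/q}.
\]
Inserting this in \eqref{Tred} gives \eqref{TPI}.
\end{proof}

\section{The initial step for the multiscale analysis}\label{secinit}

\begin{theorem}\label{thminit}
For all $\lambda\le E$, finite $\La$, and distinct low $X,Y\subset\La$,
\[
[R_\La(\lambda;X,Y)]_4\le C\eps|\La|^{k+1}.
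\]
\end{theorem}

\begin{proof}
Since $X\ne Y$, we have
\[
(\omega(X)-\lambda)R_\La(\lambda;X,Y)=-\sum_{X'}W_\La(X,X')R_\La(\lambda;X',Y).
\]
By \eqref{row}, $|R_\La(\lambda;X,Y)|\le\eta k\,|\omega(X)-\lambda|^{-1}\norm{R_\La(\lambda)}$. The density of $\omega(X)$ is bounded by $b$, so $[\,|\omega(X)-\lambda|^{-1}]_2\le8b$. The claim follows from \eqref{mom}, Theorem~\ref{thmweg}, and $\eta\le C_1\eps$.
\end{proof}

\section{The multiscale analysis}\label{secmsa}

\subsection{The single energy multiscale analysis}

The next proposition is a rescaling inequality in the spirit of \cite{AW}. We have no conditional bound on the resolvent that joins two boxes, so we remove it by H\"older's inequality. This is why the exponent $q$ grows with the scale.

\begin{proposition}\label{proprec}
Let $0<\delta\le\frac1{10}$, $\theta=(1-\delta)^2/2$, and $c=\delta/(12k)$. For $j\ge1$ and $L\ge1/c$,
\begin{equation}\label{rec}
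a_j(L)\le e^{C\log^2L}\bigl(a_j(\theta L)^2+a_{j-1}(cL)+e^{-cL}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda\le E_j$, and let $X,X'\subset\La$ be low with $d_H(X,X')\ge L$. Put $r_1=2cL$ and $r_2=(1-\delta)L/2$. Then $3kr_1=\delta L/2$. Both radii lie in $[2,L/2]$, so $q(L)\ge q(r_i)+2$.

Suppose first that one of the boxes of radius $r_1$ at $X$ and $X'$ is partially interactive. Since $R_\La(\lambda)$ is self-adjoint, we may assume that it is $D_{r_1}(X)$. We combine \eqref{one}, \eqref{mom}, Theorem~\ref{thmweg}, and \eqref{TPI} with $s=cL$, and get
\[
[R_\La(\lambda;X',X)]_{q(L)}\le|\La|^{k+1}e^{C\log^2L}\bigl(a_{j-1}(cL)+e^{-cL}\bigr).
\]

If both are fully interactive, then $X$ and $X'$ have diameter at most $\delta L/2$, so $\dist(X,X')\ge L-\delta L/2>2r_2$. The boxes of radius $r_2$ are disjoint, and therefore the two factors $T$ in \eqref{two} are independent. By \eqref{mom}, Theorem~\ref{thmweg}, and \eqref{TFI} with $s=(1-\delta)r_2=\theta L$,
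\[
[R_\La(\lambda;X',X)]_{q(L)}\le|\La|^{k+1}e^{C\log^2L}\bigl(a_j(\theta L)+e^{-\delta r_2}\bigr)^2 .
\]
Since $2\delta r_2\ge cL$, the two cases together give \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmsa}(i)]
Let $J=\lceil4E/3\rceil$, so that $E_J=E$, and choose $\zeta=\zeta_J<\dots<\zeta_1<\zeta_0<1$. Fix $\delta$ so small that $2\theta^{\zeta_0}>1$. Then $2\theta^{\zeta_j}>1$ for every $j$, and there is $L_0\ge1/c$ such that
\begin{equation}\label{close}
e^{C\log^2L}\Bigl(e^{-2(\theta L)^{\zeta_j}}+2e^{-(cL)^{\zeta_{j-1}}}+e^{-cL}\Bigr)\le e^{-L^{\zeta_j}}
\end{equation}
for $L\ge L_0$ and $1\le j\le J$, with $C$ as in \eqref{rec}. Take $p_0=e^{-L_0}$.

We claim that $a_j(L)\le e^{-L^{\zeta_j}}$ for $1\le j\le J$ and all $L\ge1$. We argue by induction on $j$. At level $j$ we may use $a_{j-1}(L)\le2e^{-L^{\zeta_{j-1}}}$ for all $L\ge1$; for $j=1$ this is Lemma~\ref{lemct}. For $L\le L_0$ the claim follows from \eqref{hyp}, because $q(L)\ge4$. If it holds for $L\le L_0\theta^{-n}$, then \eqref{rec} and \eqref{close} extend it to $L\le L_0\theta^{-n-1}$. The case $j=J$ is the assertion.
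\end{proof}

\subsection{The energy interval multiscale analysis}

To pass from one energy to all energies we use an idea of Elgart, Tautenhahn and Veseli\'c \cite{ETV}; see \cite{C} for its use with several particles. The splitting of the eigenvalues into two groups follows \cite{GK}.

\begin{proof}[Proof of Theorem~\ref{thmmsa}(ii)]
Fix $\zeta<\zeta'<\zeta''<1$, and choose $p_0$ so that part (i) holds with exponent $\zeta''$. Set $r=L/(5k)$ and $p=e^{-r^{\zeta'}}$. The estimates below hold for $L$ large.

For the box $D=D_r(X)$, let $h(\lambda)$ be the maximum of $|u_\lambda(Y')|$ over the low $Y'$ with $d_H(X,Y')\ge r/2$. Part (i), applied in $D$, and Markov's inequality give, for each $\lambda\le E$,
\[
\P\{h(\lambda)>p\}\le|D|^k\bigl(p^{-1}|D|^{k+1}e^{-(r/2)^{\zeta''}}\bigr)^{1/q(r/2)}\le p .
\]
By Fubini's theorem and Markov's inequality, outside an event of probability $(E+1)p^{1/2}$ the set $\{\lambda\in[-1,E]:h(\lambda)>p\}$ has Lebesgue measure less than $p^{1/2}$. Assume that this is so, and let
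\[
I_X=\{\lambda\in[0,E]:\dist(\lambda,\Sigma_X)>p^{1/8}\}.
\]
Given $\lambda\in I_X$, there is $\lambda'\in[\lambda-p^{1/2},\lambda]$ with $h(\lambda')\le p$. It satisfies $\dist(\lambda',\Sigma_X)\ge p^{1/8}/2$, so the resolvent identity gives $\norm{u_\lambda-u_{\lambda'}}\le2p^{1/4}$. Hence $h\le3p^{1/4}$ on $I_X$. We also have $\norm{u_\lambda}\le p^{-1/8}$ there. Applying \eqref{Tlow} with $I=I_X$,
\[
\norm{\bar v}_{\ell^1}\le2k|D|^k\bigl(3p^{1/4}+e^{-r/2}p^{-1/8}\bigr)\le p^{1/5}.
\]

For $\lambda\in I_X$, apply $P_\lambda$ to the identity $(K_\La-\lambda)u_\lambda=\delta_X+v_\lambda$. This gives $P_\lambda\delta_X=-P_\lambda v_\lambda$. Thus $\norm{P_\lambda\delta_X}\le p^{1/5}$, and
\[
\sum_{\lambda\in I_X}|P_\lambda(Y,X)|\le\sum_{X'}\bar v(X')\sum_\lambda|P_\lambda(Y,X')|\le p^{1/5},
\]
because the inner sum is at most one.

The same argument applies to $Y$ and $I_Y$. The two boxes are partially separated. By Corollary~\ref{corweg}, $I_X\cup I_Y=[0,E]$ outside an event of probability $Cr^{d(3k+1)}p^{1/8}$. On the remaining event, both quantities in \eqref{conc} are at most $2p^{1/5}$. Since $\zeta<\zeta'$, this bound and the total exceptional probability are below $e^{-L^\zeta}$ for large $L$.
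\end{proof}

\section{From the multiscale analysis to localization}\label{secloc}

We prove Corollary~\ref{corloc}. Fix $\zeta<\zeta'<\zeta_*$, and identify $(\cH,\pi,\Omega,H)$ with $(\cF(\Z^d),\alpha,\vac,K)$. For nonempty $X,Y$, let
\[
Q(X,Y)=\sup\{|f(K)(X,Y)|:\ |f|\le\chi_{(0,E)}\}.
\]

\begin{lemma}\label{lemQ}
For every nonempty $X$, we have $\E\sum_YQ(X,Y)e^{d_H(X,Y)^{\zeta'}}\le C$.
\end{lemma}

\begin{proof}
For finite $\La$, let $Q_\La(X,Y)=\sum_{\lambda\le E}|P_\lambda(X,Y)|\le1$, and set
\[
m(X)=\sum_Y\E Q_\La(X,Y)\,e^{d_H(X,Y)^{\zeta'}} .
\]
The function $\E Q_\La$ satisfies \eqref{sub} in each variable. Since $d_H$ is an integer valued metric, the weight meets the condition on $\phi$ in Lemma~\ref{lemhigh}, also in each variable.

Let $X$ be low. By \eqref{conc}, $\E Q_\La(X,Y)\le C\exp(-d_H(X,Y)^{\zeta_*})$ for low $Y$. There are at most $(k(2n+1)^d)^k$ low configurations within distance $n$ of $X$. So Lemma~\ref{lemhigh} gives $m(X)\le C$. For high $X$, \eqref{sub} and \eqref{row} give $m(X)\le2\eta\max m\le\frac12\max m$. Hence $\max m\le C$, uniformly in $\La$.

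Finally, $Q(X,Y)$ is the total variation of a spectral measure on an open interval, so continuous $f$ suffice in its definition. By Proposition~\ref{propdress}(iv), $Q\le\liminf_\La Q_\La$ along an increasing sequence of cubes. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of spectral localization]
Almost surely, $Q(X,\cdot)$ is summable for every $X$. It dominates the vectors $e^{-itK}\chi_{(0,E)}(K)\delta_X$, which therefore form a precompact set as $t$ varies. By Wiener's theorem, $\chi_{(0,E)}(K)\delta_X$ lies in the pure point subspace. These vectors span a dense subspace of the range of $\chi_{(0,E)}(K)$, and the eigenvalue $0$ is simple.

By Theorem~\ref{thmmsa}(ii) for $\La=\Z^d$ and the Borel--Cantelli lemma, almost surely, for each low $X$, the bounds \eqref{conc} hold for all but finitely many low $Y$. Let $\lambda\in(0,E)$ be an eigenvalue. A normalized eigenvector $\psi$ has $\scal{\psi,N\psi}\le\frac43E\le k/3$, so at least half of $\norm\psi^2$ sits on low configurations. It follows that
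\[
\tr P_\lambda\le2\sum_{Y\ \mathrm{low}}\norm{P_\lambda\delta_Y}^2,
\]
and that $P_\lambda\delta_X\ne0$ for some low $X$. For this $X$, the second bound in \eqref{conc} forces $\norm{P_\lambda\delta_Y}\le\exp(-d_H(X,Y)^{\zeta_*})$ for all but finitely many low $Y$. Thus $\tr P_\lambda<\infty$.
\end{proof}

\begin{proof}[Proof of eigenstate localization]
For the ground state take $O=1$. Any other eigenvector $\psi$ with eigenvalue $\lambda<E$ is a finite linear combination of vectors $P_\lambda\delta_X$, and $|P_\lambda(Y,X)|\le Q(X,Y)$. By Lemma~\ref{lemQ}, almost surely for all such $\psi$,
\[
\sum_Y|\psi(Y)|\exp\Bigl(\max_{y\in Y}\norm y_\infty^{\zeta'}\Bigr)<\infty .
\]
So $O=\sum_Y\psi(Y)\alpha^{-1}(\sigma_Y^+)$ converges in norm, and $\alpha(O)\vac=\psi$.

The terms with $Y\not\subset B_{r/2}(0)$ have total norm at most $C_\psi e^{-(r/2)^{\zeta'}}$. In each remaining term, replace $\alpha^{-1}$ by $\alpha^{-1}_{B_r(0)}$. All the factors $\alpha^{-1}(\sigma_y^+)$ and their replacements have norm one, so by \eqref{qloc} this changes $\alpha^{-1}(\sigma_Y^+)$ by at most $C|Y|e^{-r/2}\le Cr^de^{-r/2}$. The resulting operator belongs to $\cA_{B_r(0)}$, and the claim follows since $\zeta<\zeta'$.
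\end{proof}

\begin{proof}[Proof of dynamical localization]
Let $\La'=B_{s/2}(Z')$, and let $\Pi$ be the projection onto the configurations that meet $\La'$. We have $\Psi_f=f(K)\alpha(A)\vac$, so $\norm{\Psi_f}\le1$ and
\[
\norm{\Pi\Psi_f}\le\sum_{X\ne\emptyset}m_A(X)\sum_{Y\cap\La'\ne\emptyset}Q(X,Y).
\]
In each term, $s/2\le\max_{x\in X}\dist(x,Z)+d_H(X,Y)$. By \eqref{major} and Lemma~\ref{lemQ},
\[
\E\sup_f\norm{\Pi\Psi_f}\le C_\ell e^{-(s/2)^{\zeta'}} .
\]
Let $G=\alpha_{\La'}(A')-\alpha_{\La'}(A')(\emptyset,\emptyset)\in\cA_{\La'}$. By \eqref{qloc}, it differs from $\alpha(A')-\varphi(A')$ by at most $C_\ell e^{-s/2}$ in norm. Moreover $\norm G\le2$ and $(1-\Pi)G(1-\Pi)=0$. Hence $|\scal{\Psi_f,G\Psi_f}|$ and $|\scal{\vac,G\Psi_f}|$ are at most $4\norm{\Pi\Psi_f}$. This proves \eqref{dyn1} and \eqref{dyn2}.
\end{proof}

\appendix

\section{The dressing transformation}\label{apdress}

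In this appendix we prove Proposition~\ref{propdress}(i)--(iii). All constants are absolute unless indicated, and $\eps$ is assumed small. For complex fields, the adjoint is defined by $O^*(\omega)=O(\bar\omega)^*$, which preserves analyticity and the norm $\sn\cdot$. We write $H_0=\sum_x\omega_xn_x$.

For $O\in\cA_Z$, let
\[
O^+=\sum_{\emptyset\ne X\subset Z}O(X,\emptyset)\sigma_X^+,\qquad O^-=((O^*)^+)^*,\qquad O^{\mathrm r}=O-O(\emptyset,\emptyset)-O^+-O^- .
\]
Then $O^{\mathrm r}$ is regular, and
\[
\sn{O^+}=\sum_{X\ne\emptyset}\bar O(X,\emptyset)\le\sn O,\qquad\sn{O^{\mathrm r}}\le4\sn O .
\]
These operations act on interactions term by term. We call $\Phi$ a \emph{creation} interaction if $\Phi=\Phi^+$.

The commutator of two interactions is defined by
\[
[\Phi,\Phi']_Z=\sum_{Z_1\cup Z_2=Z,\ Z_1\cap Z_2\ne\emptyset}[\Phi_{Z_1},\Phi'_{Z_2}],
\]
so that $[\Phi,\Phi']_\La=[\Phi_\La,\Phi'_\La]$ for every finite $\La$. Commutators with $H_0$ are taken term by term. A site of $Z$ lies in $Z_1$ or in $Z_2$, and $|Z_i|e^{-\delta|Z_i|}\le1/(e\delta)$. This gives the standard estimate (compare \cite{ADHH})
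\begin{equation}\label{comm}
\norm{[\Phi,\Phi']}_{\kappa-\delta}\le\tfrac2\delta\norm\Phi_\kappa\norm{\Phi'}_\kappa,\qquad0<\delta\le\kappa .
\end{equation}
Applying it $n$ times with $\delta/n$, and using $n^n\le e^nn!$, we obtain
\begin{equation}\label{lie}
\sum_{n\ge1}\tfrac1{n!}\norm{\ad_S^n\Phi}_{\kappa-\delta}\le\tfrac{12}\delta\norm S_\kappa\norm\Phi_\kappa\quad\text{if }\norm S_\kappa\le\tfrac\delta{12}.
\end{equation}
Let $\norm\Phi'_\kappa$ be defined like $\norm\Phi_\kappa$, with an extra factor $|Z|$ in the sum. Then $\norm\Phi'_{\kappa-\delta}\le\delta^{-1}\norm\Phi_\kappa$.

The following lemma solves the linearized problem with no loss in $\kappa$.

\begin{lemma}\label{lemhom}
Let $D=D^*$ be a regular interaction with $\norm D'_\kappa\le\frac18$. Let $\Phi=\Phi^++(\Phi^+)^*$, and put $\nu=\norm{\Phi^+}_\kappa$. There is an interaction $S=-S^*$ such that $G=[S,H_0+D]$ satisfies $(G+\Phi)^\pm=0$, and
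\[
\norm S_\kappa\le8\nu,\qquad\norm G_{\kappa-\delta}\le6\nu/\delta\quad\text{for }0<\delta\le\min\{1,\kappa\} .
\]
\end{lemma}

\begin{proof}
For a creation interaction $v$, with $v_Z=\sum_Xv_{Z,X}\sigma_X^+$, let $\cS v$ be obtained by dividing each $v_{Z,X}$ by $\omega(X)$. Since $\operatorname{Re}\omega(X)\ge|X|/2$, we have $\norm{\cS v}_\kappa\le2\norm v_\kappa$. Also $[H_0,\cS v]=v$. We claim that
\begin{equation}\label{contr}
\norm{[D,\cS v]^+}_\kappa\le4\norm D'_\kappa\norm v_\kappa .
\end{equation}
By regularity, $[D_{Z'},\sigma_X^+]\vac=D_{Z'}\delta_X$, which vanishes unless $Z'$ meets $X$. So a triple $(Z,X,Z')$ contributes to the weighted sum at a site $x\in Z\cup Z'$ only if $Z'\cap X\ne\emptyset$, and its contribution is at most
\[
2|X|^{-1}\sup_\omega|v_{Z,X}|\,\sn{D_{Z'}}\,e^{\kappa|Z|+\kappa|Z'|}.
\]
If $x\in Z$, sum first over $Z'$. This gives a factor $|X|\norm D_\kappa$, which cancels $|X|^{-1}$. If $x\in Z'$, sum first over $(Z,X)$, which gives at most $2|Z'|\norm v_\kappa$. Each case yields at most $2\norm D'_\kappa\norm v_\kappa$, and \eqref{contr} follows.

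By a Neumann series, the equation $v+[D,\cS v]^+=\Phi^+$ has a solution with $\norm v_\kappa\le2\nu$. Put $S=\cS v-(\cS v)^*$. Then $\norm S_\kappa\le8\nu$ and $G=-v-v^*+[S,D]$. The terms of $(\cS v)^*$ and of $D$ annihilate $\vac$, so $[(\cS v)^*,D]^+=0$. Hence $G^+=-v-[D,\cS v]^+=-\Phi^+$. Since $G=G^*$, also $G^-=-\Phi^-$. The bound on $G$ follows from \eqref{comm}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propdress}(i) and (ii)]
Let $\kappa_j=3+2^{-j}$. We construct self-adjoint interactions $D_j$, $\Phi_j$ and $c_j$, where $D_j$ is regular, $\Phi_j=\Phi_j^++\Phi_j^-$, and $c_j$ is scalar, such that
\begin{equation}\label{ind}
\nu_j:=\norm{\Phi_j^+}_{\kappa_j}\le\eps8^{-j},\qquad\norm{D_j}'_{\kappa_j}\le C\eps\le\tfrac18 .
\end{equation}
Since $\sn{V_Z}\le2^{|Z|/2}\norm{V_Z}$, we have $\norm V_5\le1$. So the decomposition $\eps V=c_0+D_0+\Phi_0$ satisfies \eqref{ind}.

At step $j$, take $S_j$ and $G_j$ from Lemma~\ref{lemhom}, with $\delta=2^{-j}/6$. Then
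\[
e^{\ad S_j}(H_0+c_j+D_j+\Phi_j)=H_0+c_j+D_j+(G_j+\Phi_j)+\Xi_j,
\]
where
\[
\Xi_j=\sum_{n\ge1}\ad_{S_j}^n\Bigl(\frac{G_j}{(n+1)!}+\frac{\Phi_j}{n!}\Bigr).
\]
By \eqref{ind}, $\norm{S_j}_{\kappa_j}\le\delta/12$. Hence \eqref{lie} gives $\norm{\Xi_j}_{\kappa_j-2\delta}\le C4^j\nu_j^2$. Define
\[
\Phi_{j+1}=\Xi_j^++\Xi_j^-,\qquad D_{j+1}=D_j+(G_j+\Phi_j+\Xi_j)^{\mathrm r},
\]
and add the scalar parts to $c_j$ to obtain $c_{j+1}$. Since $\kappa_{j+1}=\kappa_j-3\delta$,
\[
\nu_{j+1}\le C4^j\nu_j^2,\qquad\norm{D_{j+1}-D_j}'_{\kappa_{j+1}}+\norm{c_{j+1}-c_j}_{\kappa_{j+1}}\le C4^j\nu_j\le C\eps2^{-j}.
\]
The constants here use only the bound $\norm{D_j}'_{\kappa_j}\le\frac18$, so \eqref{ind} propagates for small $\eps$.

Thus $D_j$ converges in $\norm\cdot_3$ to a regular interaction $W$ with $\norm W_3\le C\eps$, while $c_j$ converges and $\Phi_j\to0$. For real $\omega$ and finite $\La$, the products $e^{S_{j,\La}}\cdots e^{S_{0,\La}}$ are unitary and converge to a unitary $U_\La$. Restriction to $\La$ respects commutators, so (ii) follows.
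\end{proof}

\begin{proof}[Proof of Proposition~\ref{propdress}(iii)]
Regard $A\in\cA_Z$ as an interaction with a single term, so that $\norm A_3\le e^{4|Z|}\norm A$. We have $\norm{S_j}_3\le8\eps8^{-j}$. Apply \eqref{lie} to $e^{\pm\ad S_j}$ with $\delta=2^{-j-1}$. It follows that any finite product of these maps, with each $j$ used at most once and in any order, sends $A$ to an interaction of $\norm\cdot_2$-norm at most $C\norm A_3$. All the terms of this interaction are indexed by sets containing $Z$. Those not contained in $\La$ have at least $\dist(Z,\La^c)$ elements.

Letting the number of factors tend to infinity, we obtain
\[
\norm{\alpha_{\La'}^{\pm1}(A)-\alpha_\La^{\pm1}(A)}\le C_{|Z|}\norm Ae^{-\dist(Z,\La^c)}\quad\text{for } Z\subset\La\subset\La' .
\]
So $\alpha_\La$ and $\alpha_\La^{-1}$ converge pointwise on $\cA$. They are isometric, so their limits are mutually inverse automorphisms, and \eqref{qloc} holds.

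The same use of \eqref{lie} shows that the interactions $e^{\ad S_j}\cdots e^{\ad S_0}A$ converge in $\norm\cdot_2$ to an interaction $(A_{Z_1})_{Z_1\supset Z}$ whose sum is $\alpha(A)$. Then $m_A(X)=\sum_{Z_1\supset X}\bar A_{Z_1}(X,\emptyset)$ satisfies \eqref{major}.
\end{proof}

\section{The ground state representation}\label{apgns}

\begin{proof}[Proof of Proposition~\ref{propdress}(iv)]
If $W_Z(Y,X)\ne0$, then $X$ meets $Z$ and $|Y|\le|X||Z|$. So on $\cF^+(\Z^d)$ the row and column sums of $WN^{-1}$ are at most $\eta$, and $\norm{W\psi}\le\eta\norm{N\psi}\le\eta\norm{H_0\psi}$. By the Kato--Rellich theorem, $K=H_0+W$ is essentially self-adjoint on the finitely supported vectors.

The operators $H_0+W_\La$ converge to $K$ on this common core, and hence in the strong resolvent sense \cite[Theorem~VIII.25]{RS}. They leave $\cF(\La)$ invariant and agree there with $K_\La$. This proves the convergence of $f(K_\La)(X,Y)$.

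The ground state of $H_\La$ is $U_\La^*\vac$. The expectation of a local operator $A$ in this state is $\alpha_\La(A)(\emptyset,\emptyset)$, which converges to $\varphi(A)=\alpha(A)(\emptyset,\emptyset)$. Since $\alpha$ is onto, $\vac$ is cyclic for $\alpha(\cA)$, and $(\cF(\Z^d),\alpha,\vac)$ is the GNS representation of $\varphi$. Finally, by (ii),
\[
e^{itK_\La}\alpha_\La(A)\vac=\alpha_\La\bigl(e^{itH_\La}Ae^{-itH_\La}\bigr)\vac .
\]
Letting $\La\uparrow\Z^d$ gives $e^{itK}\alpha(A)\vac=\alpha(\tau_t(A))\vac$, which identifies $K$ with $H$.
\end{proof}

\end{document}
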